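\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pee}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\widetilde}
\newcommand{\Xn}{{X^{[n]}}}

\numberwithin{equation}{section}

\begin{document}

\title[Rational and entire curves on the Hilbert schemes]
{The Green-Griffiths-Lang conjecture for the Hilbert schemes of points
on surfaces with $c_1^2 > c_2$ and large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the rational curves and the entire curves on the Hilbert scheme $\Xn$
of points on a minimal surface $X$ of general type. Assume that
$\sigma = 1 - c_2(X)/K_X^2$ is positive. We prove the strong
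Green-Griffiths-Lang conjecture for $\Xn$ whenever
$$
5000\,(n-1) \le \sigma^4 K_X^2 .
$$
That is, one proper closed subset of $\Xn$ contains every entire curve and
every subvariety which is not of general type. This extends the theorems of
Bogomolov and McQuillan to varieties of arbitrarily large dimension, under
hypotheses on the Chern numbers of $X$ alone. For an arbitrary minimal surface
of general type and $n$ in a similar range, we reduce Lang's conjecture for
$\Xn$ to a bound for the canonical degree of the curves in $X$. The main tool
is an effective divisor on $\Xn$ obtained from the quantum Lov\'asz local lemma.
\end{abstract}

\maketitle

\section{\bf Introduction}

Holomorphic two-forms force most Gromov-Witten invariants of the Hilbert scheme
$\Xn$ of points on a complex projective surface $X$ to vanish. Let
$B_n \subset \Xn$ be the divisor of non-reduced subschemes. Suppose that $X$ is
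a simply connected minimal surface of general type with a reduced irreducible
canonical curve, and that $2n-3 < K_X^2$. Then the vanishing theorem and the
dimension count of Hu, Li and Qin \cite[\S 3]{HLQ} show that only the curve
classes contracted by the Hilbert-Chow morphism can have non-zero invariants.
Thus, while $n$ is small compared with $K_X^2$, the virtual count finds no
rational curves outside $B_n$.

Actual rational curves outside $B_n$ may well exist in this range. Every
base point free pencil of degree at most $n$ on the normalization of a curve
in $X$ gives one. Since $\Xn$ is of general type, the conjectures of
Green-Griffiths and Lang predict that all of them lie in a proper closed subset,
and that the same is true of the entire curves, i.e., the non-constant
holomorphic maps $\C \to \Xn$. For $n = 1$ and $K_X^2 > c_2(X)$, these
statements are theorems of Bogomolov \cite{Bog} and McQuillan \cite{McQ}.
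Our main result proves them for $\Xn$ in a range of $n$ which is again linear
in $K_X^2$. Throughout, $g(C)$ is the geometric genus of an irreducible curve $C$,
and subvarieties are closed, irreducible and of positive dimension.

\begin{theorem}  \label{Intro-GGL}
Let $X$ be a minimal surface of general type with $K_X^2 > c_2(X)$, and put
$\sigma = 1 - c_2(X)/K_X^2$. Assume that
$$
5000\,(n-1) \le \sigma^4 K_X^2.
$$
Then there is a proper Zariski closed subset $\Sigma \subset \Xn$ such that
\begin{enumerate}
\item[{\rm (i)}] every subvariety of $\Xn$ not contained in $\Sigma$ is of
general type;

\item[{\rm (ii)}] every irreducible curve $\Gamma \not\subset \Sigma$ satisfies
$K_\Xn \cdot \Gamma \le \dfrac{100\,n}{\sigma} \big(2g(\Gamma) - 2\big)$;

\item[{\rm (iii)}] every entire curve in $\Xn$ is contained in $\Sigma$.
\end{enumerate}
\end{theorem}

Once $n$ and a positive lower bound for $\sigma$ are fixed, the theorem covers
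all the surfaces outside finitely many deformation families. It applies to all
the \'etale covers of large degree of a surface with $K_X^2 > c_2(X)$. Applied
to the simply connected surfaces of \cite{RU}, it gives simply connected
varieties of every even dimension which satisfy the strong
Green-Griffiths-Lang conjecture.

The algebraic part of the argument works for every surface of general type.
For a real number $A \ge 1$, call an irreducible curve $C \subset X$
{\it $A$-exceptional} if
$$
K_X \cdot C > A\big(2g(C) - 2\big).
$$
Let $D_C \subset \Xn$ be the divisor of the subschemes which meet $C$.

\begin{theorem}  \label{Intro-Lang}
Let $X$ be a minimal surface of general type, let $A \ge 1$, and assume that
$192\,A^4(n-1) \le K_X^2$. Then there is a proper Zariski closed subset
$\Sigma_n \subset \Xn$ such that every subvariety of $\Xn$ which is not of
general type lies either in $\Sigma_n$ or in $D_C$ for some $A$-exceptional
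curve $C$.
\end{theorem}

For example, a very general surface of degree $d \ge 6$ in $\Pee^3$ has no
$A$-exceptional curves for $A = (d-4)/(d-5)$, by \cite{Cle}. So Lang's
conjecture on subvarieties holds for its Hilbert schemes with $n$ up to
about $d^3/192$.

Both theorems rest on the following result about the effective cone of $\Xn$.

\begin{theorem}  \label{Intro-Eff}
Let $X$ be a minimal surface of general type, and let $t$ be a positive
rational number such that
\begin{equation}  \label{Range}
(n-1)\,P(t) < t^4 K_X^2, \qquad \text{where } P(t) = 2 + \frac{32}{3}\,t + 16\,t^2.
\end{equation}
Then $2tK_\Xn - B_n$ is $\Q$-linearly equivalent to an effective $\Q$-divisor.
\end{theorem}

A curve in $\Xn$ gives an $n$-sheeted cover of itself together with a map to $X$.
Theorem~\ref{Intro-Eff} bounds the ramification of this cover from above, while
the negativity of the tangent bundle of $X$ bounds it from below. For small $t$
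the two bounds are incompatible when the curve is rational or entire.
The classical upper bound comes from a Vandermonde determinant and needs
a small line bundle with $n$ sections, which a given surface need not have.
We work instead with high multiples of $tK_X$, and impose the vanishing
conditions along the $\binom n2$ diagonals of $X^n$ at once. Counting
parameters would only reach $n$ of the order of $\sqrt{K_X^2}$. The linear range
comes from the quantum Lov\'asz local lemma of Ambainis, Kempe and Sattath
\cite{AKS}.

The closest earlier work is that of Cadorel, Campana and Rousseau \cite{CCR}.
They conjectured that pseudo-hyperbolicity passes from a variety of dimension at
least two to its symmetric powers, and they posed the case of ample cotangent
bundle as an open problem. Their criterion requires jet differentials whose base
locus does not dominate $X$ and whose vanishing order along a very ample divisor
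exceeds $2n(n-1)$ times their degree. It gives the hyperbolicity of the $n$-th
symmetric power of a generic hypersurface whose degree is at least of the order
of $n^2$. They also treated varieties of large irregularity. Garcia-Fritz and
Pasten \cite{GP} studied the hyperbolicity of symmetric powers through
Nevanlinna theory on finite covers of $\C$, and we use the same translation.
For $n = 1$, a proof of the conjecture for all surfaces of general type has
recently been announced by Guo, Hou and Xie \cite{GHX}; it is not used here.

A surface with ample cotangent bundle has $K_X^2 > c_2(X)$. Hence
Theorem~\ref{Intro-GGL} solves the problem of \cite{CCR} for surfaces in the
stated range of $n$. We do not prove the conjecture for a fixed surface and
all $n$, and Remark~\ref{RmkLimit} explains why our method cannot do so.
The constants have not been optimized.

Here is the plan of the paper. In \S 2 we attach a cover to a map into $\Xn$.
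Theorem~\ref{Intro-Eff} is proved in \S 3 and Theorem~\ref{Intro-Lang} in \S 4.
In \S 5 we carry the arguments of Bogomolov, McQuillan and Brunella over to
ramified covers of $\C$. The proof of Theorem~\ref{Intro-GGL} is completed in \S 6.

\section{\bf Hilbert schemes and spectral covers}

This section fixes the notation and records two facts about maps into $\Xn$.

Let $X$ be a smooth complex projective surface. We use the following standard
facts (see \cite{Fog1, Fog2}). The Hilbert scheme $\Xn$ is smooth, and the
Hilbert-Chow morphism $\Xn \to X^{(n)}$ is an isomorphism outside the
irreducible divisor $B_n$. We put $B_1 = 0$. For a line bundle $L$ on $X$,
the bundle $L^{\boxtimes n}$ on $X^n$ descends to $X^{(n)}$, and we denote its
pull-back to $\Xn$ by $D_L$. Then
\begin{equation}  \label{Basic}
K_\Xn = D_{K_X}, \qquad H^0(\Xn, D_L) = H^0(X^n, L^{\boxtimes n})^{S_n}.
\end{equation}

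The universal subscheme $\mathcal Z_n \subset \Xn \times X$ is finite and flat
of degree $n$ over $\Xn$, and $D_L$ is the norm of the pull-back of $L$ to
$\mathcal Z_n$. This cover is \'etale outside $B_n$. Near a general point of
$B_n$, it consists of a simply branched double cover and $n-2$ unramified sheets.
Therefore its discriminant divisor is exactly $B_n$.

Let $Y$ be either a smooth projective variety or $\C$. Let $f: Y \to \Xn$ be
a holomorphic map with $f(Y) \not\subset B_n$. The {\it spectral cover} of $f$
is the normalization $Z$ of $Y \times_\Xn \mathcal Z_n$, with its two maps
$$
\pi: Z \to Y, \qquad \mu: Z \to X.
$$
The space $Z$ may be disconnected. The map $\pi$ is finite of degree $n$, and
$(\pi, \mu)$ is injective on a dense open subset. Let $R$ be the ramification
divisor of $\pi$.

\begin{lemma}  \label{Spectral}
We have $\pi_*R \le f^*B_n$. For every line bundle $L$ on $X$, the norm of
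$\mu^*L$ under $\pi$ is $f^*D_L$.
\end{lemma}

\begin{proof}
Discriminants and norms commute with base change, and norms do not change under
normalization. Over the generic point of a prime divisor of $Y$, the structure
sheaf of $Y \times_\Xn \mathcal Z_n$ is a sublattice of $\pi_*\mathcal O_Z$.
So its discriminant is a multiple of the discriminant of $\pi_*\mathcal O_Z$,
and the divisor of the latter is $\pi_*R$.
\end{proof}

\section{\bf An effective divisor on the Hilbert scheme}

The goal of this section is Theorem~\ref{Intro-Eff}. The first lemma is a special
case of the quantum Lov\'asz local lemma \cite{AKS}, in the sharper form of
\cite{SMLM}. We include the short proof of this case.

\begin{lemma}  \label{LLL}
Let $W$ be a vector space of dimension $N \ge 1$, and let $U \subset W \otimes W$
be a subspace of codimension $q$. For $i < j \le k$, let
$U_{ij} \subset W^{\otimes k}$ be the tensor product of $U$, placed in the
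factors $i$ and $j$, with the remaining factors. Put
$E_k = \bigcap_{i<j} U_{ij} \subset W^{\otimes k}$.
If $4(n-1)q \le N^2$, then $E_n \ne 0$.
\end{lemma}

\begin{proof}
Put $Q = (W \otimes W)/U$ and $e_k = \dim E_k$, so that $e_0 = 1$ and $e_1 = N$.
For $i < k$, projecting the factors $i$ and $k$ to $Q$ gives a map
$$
p_i: E_{k-1} \otimes W \to Q \otimes W^{\otimes (k-2)},
$$
and $E_k$ is the common kernel of $p_1, \ldots, p_{k-1}$. An element of
$E_{k-1} \otimes W$ already satisfies all the conditions which involve
neither $i$ nor $k$. So the image of $p_i$ lies in $Q \otimes E_{k-2}$, and
$$
e_k \ge N e_{k-1} - (k-1)\,q\,e_{k-2}.
$$
If $k \le n$ and $e_{k-1} \ge (N/2)e_{k-2}$, this gives
$e_k \ge \big(N - 2(k-1)q/N\big)e_{k-1} \ge (N/2)e_{k-1}$.
By induction, $e_n \ge (N/2)^n > 0$.
\end{proof}

From now on, $X$ is a minimal surface of general type.

\begin{lemma}  \label{SymBound}
Let $\kappa > K_X^2$. There is a constant $c$ such that for all integers
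$a, b \ge 0$,
$$
h^0\big(X, S^a\Omega_X(bK_X)\big)
\le (a+1)\left(\frac{\kappa\,(a+b)^2}{2} + c\,(a+b+1)\right).
$$
\end{lemma}

\begin{proof}
Since $K_X$ is nef and big, there is an ample divisor $H$ with
$(K_X \cdot H)^2 \le \kappa H^2$. Replace $H$ by a large multiple and take a general
$C \in |H|$. The bundle $E = \Omega_X|_C$ is nef by Miyaoka's generic
semipositivity theorem \cite{Miy}. Since $E$ has rank two,
$(S^aE)^\vee \otimes (\det E)^a \cong S^aE$ is nef as well. Thus every line
subsheaf of $S^aE$ has degree at most $a\,K_X \cdot H$.

Put $G = S^a\Omega_X(bK_X)$ and $d_j = (a+b)K_X \cdot H - jH^2$. Every line
subsheaf of $G(-jC)|_C$ has degree at most $d_j$. So this bundle has no non-zero
sections if $d_j < 0$. If $d_j \ge 0$, a non-zero section cannot vanish to order
$d_j + 1$ at a point, and hence $h^0\big(G(-jC)|_C\big) \le (a+1)(d_j+1)$.
The lemma follows from $h^0(G) \le \sum_{j \ge 0} h^0\big(G(-jC)|_C\big)$.
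\end{proof}

\begin{proof}[Proof of Theorem~\ref{Intro-Eff}]
We may assume that $n \ge 2$. By \eqref{Range}, we can choose $\kappa > K_X^2$
with $(n-1)P(t)\,\kappa < t^4 (K_X^2)^2$. Let $m$ be a large integer such that
$mt$ is an integer. Put $L = \mathcal O_X(mtK_X)$ and $W = H^0(X, L)$. Then
$$
N = \dim W = \frac{t^2K_X^2}{2}\,m^2 + O(m).
$$
Let $U \subset W \otimes W = H^0(X^2, L^{\boxtimes 2})$ consist of the sections
vanishing to order at least $m$ along the diagonal. The conormal bundle of the
diagonal is $\Omega_X$. By Lemma~\ref{SymBound}, the codimension $q$ of $U$
satisfies
\begin{align*}
q &\le \sum_{a=0}^{m-1} h^0\big(S^a\Omega_X(2mtK_X)\big) \\
&\le \frac{\kappa\,m^4}{2}\int_0^1 u(u+2t)^2\,du + O(m^3)
= \frac{\kappa P(t)}{16}\,m^4 + O(m^3).
\end{align*}
So $4(n-1)q \le N^2$ for large $m$. By Lemma~\ref{LLL}, some non-zero section of
$L^{\boxtimes n}$ vanishes to order at least $m$ along every diagonal
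$\{x_i = x_j\}$ of $X^n$. Replacing this section by the product of its translates
under $S_n$, and $m$ by $n!\,m$, we may assume that it is symmetric.
By \eqref{Basic}, it defines a non-zero section $s$ of $mtK_\Xn$.

Near a general point of $B_n$, the Hilbert scheme is the quotient by
a transposition of the blow-up of $X^n$ along one diagonal. The quotient map has
ramification index two along the exceptional divisor. Hence
${\rm div}(s) \ge (m/2)B_n$, and $(2/m)\,{\rm div}(s) - B_n$ is the required
$\Q$-divisor.
\end{proof}

Given $t$ satisfying \eqref{Range}, we fix such a section $s$ and let
$\Sigma_n \subset \Xn$ be its zero set. It contains $B_n$. For $n = 1$ we put
$\Sigma_1 = \emptyset$.

\begin{remark}  \label{RmkLimit}
Let $H$ be very ample on $X$ and $k = \lceil \sqrt n\, \rceil$. On the blow-up of
$X$ at $n-1$ very general points, with exceptional curves $F_i$, the class
$kH - \sum F_i$ is nef. If $2tK_\Xn - B_n$ is $\Q$-effective, then so is
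$tK_X - \sum F_i$, and therefore $t \ge (n-1)/(k\,K_X \cdot H)$. Thus for a fixed
surface, $t$ must grow at least like $\sqrt n$, whereas the arguments below need
$t < 1/2$.
\end{remark}

\section{\bf Subvarieties of the Hilbert scheme}

We now prove Theorem~\ref{Intro-Lang} by induction on the dimension of the
subvariety. Fix $A \ge 1$.

\begin{lemma}  \label{Rigid}
A positive-dimensional irreducible family of irreducible curves of constant
geometric genus in $X$ has no $A$-exceptional members. In particular, there are
at most countably many $A$-exceptional curves.
\end{lemma}

\begin{proof}
Let $g$ be the genus. There are a fibered smooth projective surface $S$ and
a generically finite morphism $\psi: S \to X$ which maps a general fiber $F$
birationally onto a member of the family. Since $K_S - \psi^*K_X$ is effective,
$0 \le \psi^*K_X \cdot F \le K_S \cdot F = 2g-2$. This proves the first claim.
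The second follows because the irreducible curves in $X$ form countably many
irreducible families of constant geometric genus.
\end{proof}

We use the following consequence of Viehweg's weak positivity theorem
\cite{Vie}; see also \cite{BP}. Let $h: M \to M'$ be a surjective morphism of
smooth projective varieties. If the components of a very general fiber have
non-negative Kodaira dimension, then
\begin{equation}  \label{Viehweg}
K_M - h^*K_{M'} \text{ is pseudo-effective}.
\end{equation}
The case of disconnected fibers reduces to that of connected fibers by Stein
factorization, resolution of singularities and the ramification formula.

\begin{proposition}  \label{SubvarProp}
Assume that $t$ satisfies \eqref{Range} and $2tA < 1$. Let $V \subset \Xn$ be
a subvariety which lies neither in $\Sigma_n$ nor in $D_C$ for any
$A$-exceptional curve $C$. Let $f: Y \to V$ be a resolution of singularities.
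Then
\begin{equation}  \label{SubvarProp.0}
K_Y - \frac{1-2tA}{nA}\,f^*K_\Xn
\end{equation}
is pseudo-effective, and $V$ is of general type.
\end{proposition}

\begin{proof}
The case $n = 1$ follows from the definitions, so let $n \ge 2$.
The divisor $K_\Xn$ is the pull-back of an ample divisor on the symmetric product
of the canonical model of $X$. The $(-2)$-curves are $A$-exceptional and
$V \not\subset B_n$, so $V$ maps birationally onto its image in this symmetric
product. Thus $f^*K_\Xn$ is nef and big, and the second assertion follows from
the first.

We prove the first assertion by induction on $\dim V$. Let $Z$ be the spectral
cover of $f$. Let $Z_i$ be a component of $Z$, of degree $n_i$ over $Y$, and
put $R_i = R|_{Z_i}$. If $\mu$ is constant on $Z_i$, then $n_i = 1$, $R_i = 0$,
and $\mu^*K_X$ is trivial on $Z_i$.

Suppose that $\mu$ is not constant on $Z_i$. If $\mu(Z_i) = X$, put $X_i = X$.
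If $\mu(Z_i)$ is a curve $C$, let $X_i$ be its normalization. In the latter case
$V \subset D_C$, so $C$ is not $A$-exceptional. In both cases,
\begin{equation}  \label{SubvarProp.1}
K_{X_i} - \frac1A\,K_X|_{X_i} \text{ is nef}.
\end{equation}
Let $\W Z_i$ be a resolution of $Z_i$, and let $h: \W Z_i \to X_i$ be the induced
morphism. Let $F$ be a component of a very general fiber of $h$. The map
$\W Z_i \to V \times X$ is injective on a dense open subset, so $F$ maps
birationally onto its image $V' \subset V$. We have $\dim V' < \dim V$.
By Lemma~\ref{Rigid} and the choice of $F$, the variety $V'$ lies neither in
$\Sigma_n$ nor in $D_C$ for any $A$-exceptional $C$. So $F$ is a point or,
by induction, a variety of general type.

By \eqref{Viehweg} and \eqref{SubvarProp.1}, the class
$K_{\W Z_i} - A^{-1}h^*(K_X|_{X_i})$ is pseudo-effective. Hence so is its
push-forward to $Y$, which is
$$
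n_iK_Y + \pi_*R_i - \frac1A\,\pi_*\big(\mu^*K_X|_{Z_i}\big).
$$
Sum over the components on which $\mu$ is not constant, and let $n'$ be the sum
of their degrees. Then $1 \le n' \le n$. By Lemma~\ref{Spectral} and
\eqref{Basic}, the class
$$
n'K_Y + f^*B_n - \frac1A\,f^*K_\Xn
$$
is pseudo-effective. Since $V \not\subset \Sigma_n$, the class
$f^*(2tK_\Xn - B_n)$ is $\Q$-effective. Adding the two, we see that
$n'K_Y - (A^{-1} - 2t)f^*K_\Xn$ is pseudo-effective. As $n' \le n$ and
$f^*K_\Xn$ is nef, the class \eqref{SubvarProp.0} is pseudo-effective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Intro-Lang}]
Put $t_0 = 1/(2A) \le 1/2$. Then $P(t_0) \le 34/3 < 12$ and
$t_0^4K_X^2 \ge 12(n-1)$. So \eqref{Range} holds for a rational number $t$
slightly smaller than $t_0$, and Proposition~\ref{SubvarProp} applies.
\end{proof}

\section{\bf Ramified covers of $\C$ and surfaces with $c_1^2 > c_2$}

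In this section $K_X^2 > c_2(X)$, and we put
\begin{equation}  \label{DefA}
\sigma = 1 - \frac{c_2(X)}{K_X^2}, \qquad A = \frac{3}{\sigma}.
\end{equation}
By the Bogomolov-Miyaoka-Yau inequality, $\sigma \le 2/3$. We shall bound from
below the ramification of a finite cover of $\C$ which maps to $X$.
The arguments are those of Bogomolov \cite{Bog}, McQuillan \cite{McQ} and
Brunella \cite{Br1}. P\u aun and Sibony \cite{PS} extended them to parabolic
Riemann surfaces whose Euler characteristic is negligible compared with the
characteristic function. Here the two have the same order of magnitude and the
constant matters, so we give the proofs.

\subsection{\bf A symmetric differential and its foliations}

Put $\epsilon = 1/A$. For large divisible $m$, the Riemann-Roch theorem gives
$$
\chi\big(S^m\Omega_X(-\epsilon mK_X)\big)
= \frac{m^3}{6}\big(\sigma - 3\epsilon + 3\epsilon^2\big)K_X^2 + O(m^2) > 0.
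$$
By Serre duality, $h^2$ of this bundle equals
$h^0\big(S^m\Omega_X((1 - m + \epsilon m)K_X)\big)$. Since $\epsilon < 1/2$,
multiplication by a pluricanonical form shows that $h^2 \le h^0$. So we can fix
a non-zero section
\begin{equation}  \label{Omega}
\omega \in H^0\big(X, S^m\Omega_X(-\epsilon mK_X)\big).
\end{equation}

The section $\omega$ defines a divisor in the bundle of tangent directions of $X$.
Each component of this divisor which dominates $X$ carries a tautological
foliation. By Seidenberg's theorem, the component has a smooth projective model
$S$ on which this foliation $\F$ has reduced singularities. We fix such a model
for each component, with its generically finite morphism $\psi: S \to X$.
We write $K_\F$ and $N_\F^*$ for the canonical and the conormal bundle of $\F$,
so that $K_S = K_\F + N_\F^*$.

We recall the local structure of a reduced singularity from
\cite[Chapter 1]{Br2}. Let $v$ be a local vector field generating $\F$.
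There are exactly two formal separatrices, and they are smooth and transverse.
At a {\it non-degenerate} singularity, the linear part of $v$ is invertible and
both separatrices converge. At a {\it saddle-node}, there are analytic
coordinates in which one can take
\begin{equation}  \label{Dulac}
v = a(x,y)\,\partial_x + y^{k+1}\partial_y, \qquad a(x,0) = x, \quad k \ge 1.
\end{equation}
One separatrix is $\{y = 0\}$. The other one, called weak, may diverge, and the
restriction of $v$ to it vanishes to order $k+1$. Finally, a foliation with
infinitely many invariant algebraic curves has a rational first integral
\cite{Jou}.

\begin{lemma}  \label{Finite}
There are only finitely many $A$-exceptional curves in $X$.
\end{lemma}

\begin{proof}
If the pull-back of $\omega$ to the normalization of $C$ is non-zero, then
$\epsilon\,K_X \cdot C \le 2g(C) - 2$. So $\omega$ vanishes on the tangent
directions of every $A$-exceptional curve. Apart from finitely many, these curves
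therefore lift to invariant curves on one of the surfaces $(S, \F)$.
If $\F$ has infinitely many invariant curves, then all but finitely many of them
are general members of a pencil. Their images in $X$ are not $A$-exceptional,
by Lemma~\ref{Rigid}.
\end{proof}

\subsection{\bf Nevanlinna theory on a finite cover}

Let $Z$ be a connected Riemann surface and $\pi: Z \to \C$ a finite proper
holomorphic map with ramification divisor $R$. Let $\mu: Z \to M$ be
a holomorphic map with Zariski dense image in a smooth projective variety $M$.
For a Hermitian line bundle $L$ on $M$, an effective divisor $D$ on $Z$ and
a function $u \ge 0$ on $Z$, put
\begin{align*}
T(r, L) &= \int_1^r \frac{d\rho}{\rho}\int_{|\pi| < \rho} \mu^*c_1(L), \qquad
N(r, D) = \int_1^r \deg\big(D|_{|\pi| < \rho}\big)\frac{d\rho}{\rho}, \\
m(r, u) &= \int_0^{2\pi} \sum_{\pi(w) = re^{i\theta}} \log^+u(w)\,\frac{d\theta}{2\pi}.
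\end{align*}
Jensen's formula has two consequences. If $\lambda$ is a non-zero meromorphic
section of $\mu^*L^{-1}$ with polar divisor $D$, then
\begin{equation}  \label{FMT1}
T(r, L) \le N(r, D) + m(r, \|\lambda\|) + O(1).
\end{equation}
If $s$ is a non-zero section of $L$ on $M$ with $\|s\| \le 1$, then
\begin{equation}  \label{FMT2}
N\big(r, {\rm div}(\mu^*s)\big) + m\big(r, 1/\|\mu^*s\|\big) = T(r, L) + O(1).
\end{equation}

Fix an ample line bundle $H$ on $M$ with a positively curved metric. We call
$\mu$ {\it transcendental} if $T(r, H)/\log r \to \infty$. Since $T(r, H)$ is
convex in $\log r$, the only other possibility is $T(r, H) = O(\log r)$.
A prime denotes the derivative with respect to the coordinate of $\C$. Thus $\mu'$
is a meromorphic section of $\mu^*T_M$ whose polar divisor is at most $R$.

Let $\mu$ be transcendental, and let $\phi$ be a non-zero rational function
on $M$. The lemma on the logarithmic derivative for algebroid functions
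\cite{Val} gives
\begin{equation}  \label{LDL}
m\big(r, |(\phi \circ \mu)'/(\phi \circ \mu)|\big) = o\big(T(r, H)\big)
\end{equation}
for $r$ outside a set of finite measure. The same estimate holds for
$m(r, \|\mu'\|)$, because finitely many forms $d\phi/\phi$ provide local frames of
$\Omega_M$ at all points.

\subsection{\bf Zariski dense leaves}

In this subsection, $\mu: Z \to S$ is transcendental, has Zariski dense image,
and is tangent to the reduced foliation $\F$. The first lemma is McQuillan's
refined tautological inequality with its ramification term.

\begin{lemma}  \label{Tauto}
For every $\delta > 0$, we have $T(r, K_\F) \le N(r, R) + \delta\,T(r, H)$ for
$r$ outside a set of finite measure.
\end{lemma}

\begin{proof}
Let $k_0$ be the largest integer $k$ occurring in \eqref{Dulac}, with $k_0 = 0$ if
there are no saddle-nodes. Let $\ell > k_0 + 1$ be a large integer. Vanishing
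to order $\ell$ along all the formal separatrices at all the singular points
imposes $O(\ell)$ linear conditions. So there is a non-zero section $s$ of
$H^{\otimes d}$ with this property, where $d = O(\sqrt \ell\,)$. We normalize it
so that $\|s\| \le 1$.

The derivative $\mu'$ defines a meromorphic section $\lambda$ of
$\mu^*K_\F^{-1}$, given locally by $\mu' = \lambda \cdot (v \circ \mu)$.
Over the regular points of $\F$, its polar divisor is at most $R$. Suppose that
$\mu(w)$ is a singular point. Then the germ of $\mu$ at $w$ covers a separatrix
with some multiplicity $e$, and the restriction of $v$ to this separatrix vanishes
to order at most $k_0 + 1$. So the pole of $\lambda$ at $w$ has order at most
${\rm ord}_wR + k_0e + 1$, while $\mu^*s$ vanishes at $w$ to order at least
$\ell e$. Hence the polar divisor of $\lambda$ is at most
\begin{equation}  \label{Tauto.1}
R + \frac{k_0+1}{\ell}\,{\rm div}(\mu^*s).
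\end{equation}

Next we claim that every $p \in S$ has a neighborhood on which
\begin{equation}  \label{Tauto.2}
\max_j |v(\phi_j)/\phi_j| \ge c\,\|s\|^{k_0/\ell}
\end{equation}
for some $c > 0$ and finitely many rational functions $\phi_j$, away from their
zeros. If $p$ is a regular point, take one function which is regular at $p$ and
has $v(\phi)(p) \ne 0$. If $p$ is non-degenerate, take rational local coordinates
$x, y$ centered at $p$, and use $\max(|v(x)|, |v(y)|) \ge c\max(|x|, |y|)$.

Let $p$ be a saddle-node. By truncating the power series of the weak separatrix,
we find rational local coordinates $x, y$ in which it is given by $x = O(y^\ell)$.
Then
$$
v(x) = u_1x + b_1y^\ell, \qquad v(y) = u_2y^{k+1} + b_2x, \qquad s \in (x, y^\ell),
$$
where $u_1, u_2$ are units and $b_1, b_2$ are holomorphic. Choose a large
constant $c_1$. Where $|x| \ge c_1|y|^\ell$, the function $|v(x)/x|$ is bounded
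below. Where $|x| \le c_1|y|^\ell$, we have
$|v(y)/y| \ge c_2|y|^k \ge c\,\|s\|^{k_0/\ell}$. This proves \eqref{Tauto.2}.

Since $(\phi \circ \mu)' = \lambda \cdot (v(\phi) \circ \mu)$ and $S$ is compact,
\eqref{LDL} and \eqref{Tauto.2} give
$$
m(r, \|\lambda\|) \le \frac{k_0}{\ell}\,m\big(r, 1/\|\mu^*s\|\big) + o\big(T(r, H)\big)
$$
outside a set of finite measure. Together with \eqref{FMT1}, \eqref{FMT2} and
\eqref{Tauto.1}, this yields
$$
T(r, K_\F) \le N(r, R) + \left(\frac{(k_0+1)d}{\ell} + o(1)\right)T(r, H).
$$
Since $d/\ell \to 0$ as $\ell \to \infty$, the lemma follows.
\end{proof}

A positive $(1,1)$-current $\Phi$ on $S$ is {\it directed} by $\F$ if
$\Phi \wedge \eta = 0$ for every local section $\eta$ of $N_\F^*$. A closed
directed current has no mass on points, and in a flow box it is given by
integration along the plaques against a transverse measure. These measures are
locally finite and invariant under holonomy. The value of such a current on
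a two-form depends only on the restriction of the form to the leaves. The next
lemma is Brunella's inequality \cite{Br1}.

\begin{lemma}  \label{Normal}
Let $\Phi$ be a closed positive current directed by $\F$ whose class has
non-negative degree on every curve. Then $N_\F^* \cdot \Phi \le 0$.
\end{lemma}

\begin{proof}
Since $\F$ has a Zariski dense leaf, it has only finitely many invariant
irreducible curves $C_j$. Their union $C$ has normal crossings. By Siu's
decomposition theorem, $\Phi = \sum_j a_j[C_j] + \Phi'$, where $a_j \ge 0$ and
$\Phi'$ is closed, positive, directed, and without mass on any local analytic
curve.

Put $L = N_\F^*(C)$, a subsheaf of $\Omega_S(\log C)$. The residue along $C_j$ is
a non-zero map from the pull-back of $L$ to the structure sheaf of the
normalization of $C_j$. So $L \cdot C_j \le 0$. Since $C \cdot \Phi \ge 0$,
it suffices to prove that $L \cdot \Phi' \le 0$.

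We first show that $\Phi'$ vanishes near a saddle-node. Use the coordinates
\eqref{Dulac}, and choose $\rho > 0$ such that
${\rm Re}\,(\partial a/\partial x) \ge 1/2$ for $|x|, |y| \le \rho$. The holonomy
of the circle $\{|x| = \rho,\ y = 0\}$ is $y \mapsto y + 2\pi i\,y^{k+1} + \cdots$.
By the Leau-Fatou flower theorem, every small $y \ne 0$ has a neighborhood whose
forward iterates or backward iterates are disjoint and stay near $0$. A finite
invariant measure vanishes on such a neighborhood. Hence the support of $\Phi'$
misses $\{|x| = \rho,\ |y| \le \rho'\}$ for some $0 < \rho' \le \rho$.

The support is a union of leaves outside the singular points. So a leaf through
a point of the support with $|x| < \rho$ and $0 < |y| < \rho'$ can be continued
over every path in $\{0 < |y| < \rho'\}$, and it stays in $\{|x| < \rho\}$.
Suppose that two distinct such points lie over the same $y$. Continue them to
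points $(x_1, y)$ and $(x_2, y)$ with $y^k < 0$, and then follow the flow of $v$ in
real time $\tau \to +\infty$. Along this flow $y \to 0$ and
$\frac{d}{d\tau}\log|x_1 - x_2| \ge 1/2$, which contradicts $|x_i| < \rho$.
Thus near the saddle-node, the support lies in the union of $\{y = 0\}$ and at
most one holomorphic graph over the punctured disc. So $\Phi'$ vanishes there.

Now cover the complement of the saddle-nodes by open sets $U_i$, with generators
$\eta_i$ of $L$ and one-forms $\beta_i$ such that $d\eta_i = \beta_i \wedge \eta_i$,
as follows. In a flow box, take $\eta_i = dy$ or $dy/y$, and $\beta_i = 0$.
Near a non-degenerate singular point $p$, choose coordinates in which the
separatrices are $xy = 0$. Then $\F$ is defined by $\eta^0 = dy/y - u\,dx/x$ for
a unit $u$, and $d\eta^0 = \beta^0 \wedge \eta^0$ for the holomorphic form
$\beta^0 = u^{-1}(\partial u/\partial y)\,dy$. Let $f_p \in \{1, x, y, xy\}$ be
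the equation of the separatrices at $p$ which do not lie in $C$. Take
$$
\eta_p = f_p\,\eta^0, \qquad \beta_p = \beta^0 + df_p/f_p.
$$
Note that the restriction of $df_p/f_p$ to the leaves is holomorphic away
from $p$.

Choose a Hermitian metric on $L$. On an overlap, the form
$\beta_i - \beta_j - d\log(\eta_i/\eta_j)$ vanishes on the leaves. So the forms
$\partial\log\|\eta_i\|^2 - \beta_i$ glue to a smooth leafwise form $\gamma$ on
the regular locus, and $c_1(L) = \frac{i}{2\pi}\,d\gamma$ along the leaves.
Let $\chi_p \ge 0$ be a cut-off function supported in $U_p$ and equal to $1$
near $p$. Then $\gamma + \sum_p \chi_p\,df_p/f_p$ is the restriction to the
leaves of a smooth one-form on the complement of the saddle-nodes. The current
$\Phi'$ is closed and has compact support in this complement. Therefore
$$
L \cdot \Phi' = -\frac{1}{2\pi}\sum_p \Phi'\Big(i\,d\chi_p \wedge \frac{df_p}{f_p}\Big).
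$$
Finally, for $\varepsilon > 0$, integration by parts gives
$$
\Phi'\Big(\frac{|f_p|^2}{|f_p|^2 + \varepsilon}\; i\,d\chi_p \wedge \frac{df_p}{f_p}\Big)
= \Phi'\Big(\chi_p\; i\,\partial\bar\partial\log\big(|f_p|^2 + \varepsilon\big)\Big) \ge 0.
$$
Since $\Phi'$ has no mass on $\{f_p = 0\}$, we may let $\varepsilon \to 0$ by
dominated convergence. This proves that $L \cdot \Phi' \le 0$.
\end{proof}

\subsection{\bf The lower bound for the ramification}

We return to maps into $X$. The definitions of $T(r, L)$ and of a transcendental
map make sense whether or not the image is Zariski dense.

\begin{proposition}  \label{SMT}
Let $\pi: Z \to \C$ be a connected finite cover with ramification divisor $R$.
Let $\mu: Z \to X$ be a transcendental holomorphic map whose image lies in no
$A$-exceptional curve. If
\begin{equation}  \label{SMT.0}
N(r, R) \le c\,T(r, K_X) + O(1)
\end{equation}
for a constant $c \ge 0$, then $c \ge 1/A$.
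\end{proposition}

\begin{proof}
All the estimates below hold outside a set of finite measure. Suppose first that
$\mu(Z)$ lies in an irreducible curve $C$, with normalization $\W C$. Since $C$ is
not $A$-exceptional, it is not a $(-2)$-curve, and
$0 < K_X \cdot C \le A\big(2g(C)-2\big)$. Apply \eqref{FMT1} and \eqref{LDL} to
the derivative of the induced map $Z \to \W C$. We get
$$
\frac1A\,T(r, K_X) \le T(r, K_{\W C}) + O(1) \le N(r, R) + o\big(T(r, K_X)\big),
$$
and so $c \ge 1/A$.

Now let $\mu(Z)$ be Zariski dense. Since $K_X$ is big, \eqref{FMT2} shows that
$T(r, K_X)$ and $T(r, H)$ are comparable. Let $\omega$ be as in \eqref{Omega}.
If $\omega(\mu') \ne 0$, then it is a meromorphic section of
$\mu^*\mathcal O_X(-\epsilon mK_X)$ whose polar divisor is at most $mR$.
By \eqref{FMT1} and \eqref{LDL},
$$
\epsilon\,T(r, K_X) \le N(r, R) + o\big(T(r, K_X)\big),
$$
and again $c \ge \epsilon = 1/A$.

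If $\omega(\mu') = 0$, then $\mu$ lifts to a map into one of the surfaces $S$.
We denote the lift by $\mu$ too, and let $H$ be ample on $S$. The lift is
transcendental, Zariski dense and tangent to $\F$. We claim that $c \ge 1$.
Suppose that $c < c' < 1$. Since $\psi^*K_X$ is big, Lemma~\ref{Tauto} and
\eqref{SMT.0} give
\begin{equation}  \label{SMT.1}
T(r, K_\F) \le c'\,T(r, \psi^*K_X)
\end{equation}
for $r$ outside a set $I$ of finite measure. Write $T(r) = T(r, H)$, and consider
the positive currents of mass one defined by
$$
\Phi_r(\alpha) = \frac{1}{T(r)}\int_1^r \frac{d\rho}{\rho}\int_{|\pi| < \rho}\mu^*\alpha .
$$
For a smooth one-form $\zeta$, Stokes' formula and the Cauchy-Schwarz inequality
give
$$
|\Phi_r(d\zeta)|^2 \le {\rm const} \cdot \|\zeta\|_\infty^2 \cdot
\frac{r\log r}{T(r)^2}\,\frac{dT}{dr}.
$$
The function $T^{-2}\,dT/dr$ is integrable at infinity, while $1/(r\log r)$ is not
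integrable on the complement of $I$. So the last factor tends to zero along some
sequence $r_j \to \infty$ outside $I$. A subsequence of $\Phi_{r_j}$ then converges
to a closed positive current $\Phi$ directed by $\F$, with $H \cdot \Phi = 1$.

By \eqref{FMT2}, the class of $\Phi$ has non-negative degree on every curve.
In particular, $\psi^*K_X \cdot \Phi > 0$. Since $K_S - \psi^*K_X$ is effective,
Lemma~\ref{Normal} and \eqref{SMT.1} give
$$
\psi^*K_X \cdot \Phi \le K_S \cdot \Phi \le K_\F \cdot \Phi \le c'\,\psi^*K_X \cdot \Phi .
$$
This contradicts $c' < 1$. Hence $c \ge 1 \ge 1/A$.
\end{proof}

\section{\bf Entire curves on the Hilbert scheme}

We can now compare the upper bound of \S 3 with the lower bound of \S 5.

\begin{proof}[Proof of Theorem~\ref{Intro-GGL}]
Let $A = 3/\sigma$ as in \eqref{DefA}, and put
$$
t = \frac{97}{100}\cdot\frac{\sigma}{6}, \qquad \text{so that} \quad 2tA = \frac{97}{100}.
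$$
Since $\sigma \le 2/3$, we have $t < 1/9$ and $P(t) < 274/81 < 3.39$.
On the other hand,
$$
t^4K_X^2 \ge \frac{(0.97)^4 \cdot 5000}{1296}\,(n-1) \ge 3.41\,(n-1).
$$
So \eqref{Range} holds with $n$ replaced by any $k \le n$, and \S 3 provides
proper closed subsets $\Sigma_k \subset X^{[k]}$ for $1 \le k \le n$.

Let $\Sigma \subset \Xn$ be the union of the following sets:
\begin{enumerate}
\item[$\bullet$] the set $\Sigma_n$, which contains $B_n$;
\item[$\bullet$] the divisors $D_C$ for the $A$-exceptional curves $C$;
\item[$\bullet$] for each $k < n$, the closure of the set of reduced subschemes
which have a subset of $k$ points belonging to $\Sigma_k$.
\end{enumerate}
By Lemma~\ref{Finite}, $\Sigma$ is a proper Zariski closed subset. Since
$(1-2tA)/(nA) = \sigma/(100\,n)$, parts (i) and (ii) follow from
Proposition~\ref{SubvarProp}.

To prove (iii), suppose that $f: \C \to \Xn$ is an entire curve which is not
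contained in $\Sigma$. Choose a connected component $Z$ of its spectral cover
on which $\mu$ is not constant, and let $k$ be its degree over $\C$.
The fibers of $Z$ define a holomorphic map $\C \to X^{(k)}$ whose general value is
a reduced cycle. This map lifts to an entire curve $f_1: \C \to X^{[k]}$ with
spectral cover $Z$. By the definition of $\Sigma$, the image of $f_1$ lies neither
in $\Sigma_k$ nor in $D_C$ for any $A$-exceptional curve $C$. In particular,
$\mu(Z)$ lies in no $A$-exceptional curve.

A Hermitian metric on a line bundle $L$ on $X$ induces a continuous metric
on $D_L$. So by Lemma~\ref{Spectral}, the characteristic function of $f_1$ with
respect to $D_L$ equals the characteristic function $T(r, L)$ of $\mu$, up to
a bounded term.

If $\mu$ were not transcendental, the map $\C \to X^{(k)}$ would have
characteristic function $O(\log r)$ with respect to an ample line bundle.
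It would then extend to $\Pee^1$, and the closure of $f_1(\C)$ would be a rational
curve. This contradicts Proposition~\ref{SubvarProp}. So $\mu$ is transcendental.

Let $R$ be the ramification divisor of $Z \to \C$. We claim that
\begin{equation}  \label{Final}
N(r, R) \le 2t\,T(r, K_X) + O(1).
\end{equation}
If $k = 1$, this holds because $R = 0$ and $K_X$ is semiample. If $k \ge 2$,
let $s \in H^0(X^{[k]}, mtK_{X^{[k]}})$ be the section defining $\Sigma_k$.
Then $f_1^*s \ne 0$, and Lemma~\ref{Spectral} gives
$$
\pi_*R \le f_1^*B_k \le \frac2m\,{\rm div}(f_1^*s).
$$
Now \eqref{Final} follows from Jensen's formula applied to $f_1^*s$.

By \eqref{Final} and Proposition~\ref{SMT}, we have $2t \ge 1/A$. This contradicts
$2tA < 1$, and (iii) is proved.
\end{proof}

\begin{thebibliography}{SMLM}

\bibitem[AKS]{AKS} A. Ambainis, J. Kempe, O. Sattath,
{\em A quantum Lov\'asz local lemma}, J. ACM {\bf 59} (2012), Art. 24.

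\bibitem[BP]{BP} B. Berndtsson, M. P\u aun,
{\em Bergman kernels and the pseudoeffectivity of relative canonical bundles},
Duke Math. J. {\bf 145} (2008), 341--378.

\bibitem[Bog]{Bog} F. Bogomolov,
{\em Families of curves on a surface of general type},
Dokl. Akad. Nauk SSSR {\bf 236} (1977), 1041--1044.

\bibitem[Br1]{Br1} M. Brunella,
{\em Courbes enti\`eres et feuilletages holomorphes},
Enseign. Math. {\bf 45} (1999), 195--216.

\bibitem[Br2]{Br2} M. Brunella,
{\em Birational geometry of foliations}, IMPA Monographs {\bf 1}, Springer, 2015.

\bibitem[CCR]{CCR} B. Cadorel, F. Campana, E. Rousseau,
{\em Hyperbolicity and specialness of symmetric powers}, arXiv:2007.07572.

\bibitem[Cle]{Cle} H. Clemens, {\em Curves on generic hypersurfaces},
Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986), 629--636.

\bibitem[Fog1]{Fog1} J. Fogarty, {\em Algebraic families on an algebraic surface},
Amer. J. Math. {\bf 90} (1968), 511--521.

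\bibitem[Fog2]{Fog2} J. Fogarty,
{\em Algebraic families on an algebraic surface II},
Amer. J. Math. {\bf 95} (1973), 660--687.

\bibitem[GP]{GP} N. Garcia-Fritz, H. Pasten,
{\em Algebroid maps and hyperbolicity of symmetric powers}, arXiv:2406.00835.

\bibitem[GHX]{GHX} Guo, Hou, Xie, announcement (2026), as reported in
{\em Hyperbolicity of compact complex manifolds under a two-plane curvature
condition}, arXiv:2612.51168.

\bibitem[HLQ]{HLQ} J. Hu, W.-P. Li, Z. Qin,
{\em The Gromov-Witten invariants of the Hilbert schemes of points on surfaces
with $p_g > 0$}, arXiv:1406.2472.

\bibitem[Jou]{Jou} J.-P. Jouanolou,
{\em Hypersurfaces solutions d'une \'equation de Pfaff analytique},
Math. Ann. {\bf 232} (1978), 239--245.

\bibitem[McQ]{McQ} M. McQuillan, {\em Diophantine approximations and foliations},
Publ. Math. IH\'ES {\bf 87} (1998), 121--174.

\bibitem[Miy]{Miy} Y. Miyaoka,
{\em Deformations of a morphism along a foliation and applications},
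Proc. Sympos. Pure Math. {\bf 46}, Part 1 (1987), 245--268.

\bibitem[PS]{PS} M. P\u aun, N. Sibony,
{\em Value distribution theory for parabolic Riemann surfaces}, arXiv:1403.6596.

\bibitem[RU]{RU} X. Roulleau, G. Urz\'ua,
{\em Chern slopes of simply connected complex surfaces of general type are dense
in $[2,3]$}, Ann. of Math. {\bf 182} (2015), 287--306.

\bibitem[SMLM]{SMLM} O. Sattath, S. Morampudi, C. Laumann, R. Moessner,
{\em When a local Hamiltonian must be frustration-free},
Proc. Natl. Acad. Sci. USA {\bf 113} (2016), 6433--6437.

\bibitem[Val]{Val} G. Valiron,
{\em Sur la d\'eriv\'ee des fonctions alg\'ebro\"\i des},
Bull. Soc. Math. France {\bf 59} (1931), 17--39.

\bibitem[Vie]{Vie} E. Viehweg,
{\em Weak positivity and the additivity of the Kodaira dimension for certain
fibre spaces}, Adv. Stud. Pure Math. {\bf 1} (1983), 329--353.

\end{thebibliography}

\end{document}
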